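\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[centering,margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\RS}{\mathscr{R}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ep}{\varepsilon}

\title{Universality for simplicial and neighborly polytopes in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Realization space, universality theorem, simplicial polytope, neighborly polytope}
\subjclass[2020]{Primary 52B11; Secondary 52B40, 14P10, 68Q17}

\begin{document}

\begin{abstract}
We show that all open primary basic semialgebraic sets occur, up to stable equivalence, as realization spaces of simplicial $4$-polytopes, and also of neighborly simplicial $d$-polytopes for any fixed odd $d\ge5$. As a consequence, polytopality of simplicial $3$-spheres is complete for the existential theory of the reals.
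\end{abstract}

\maketitle

\section{Introduction}

Since the work of Mn\"ev \cite{Mnev}, realization spaces of polytopes are known to be as complicated as semialgebraic sets can be. His theorem has been sharpened in two directions: one can bound the dimension, or one can ask for simplicial polytopes.

\begin{thm}\label{thm:known}
Let $S$ be a nonempty primary basic semialgebraic set defined over $\Z$.
\begin{enumerate}
\item[\bf(i)] \textup{(Richter-Gebert \cite{RG})} Some \textbf{$4$-polytope} has a realization space stably equivalent to $S$.
\item[\bf(ii)] \textup{(Adiprasito--Padrol \cite{AP})} If $S$ is open, then so does some \textbf{neighborly simplicial polytope}.
\end{enumerate}
\end{thm}

The polytopes in (i) are far from simplicial, and the dimension in (ii) grows with the complexity of $S$. Whether simplicial polytopes are universal in any fixed dimension has remained open; see \cite{AP}, \cite[Section~1]{APT} and \cite[CG69]{SCM}. Even NP-hardness of the Simplicial Steinitz Problem in fixed dimension is listed as open in \cite{KP}. What was known are examples: a simplicial $4$-polytope with disconnected realization space \cite{BEK}\cite{BG} and, recently, simplicial $d$-polytopes with noncontractible realization spaces for all $d\geq 5$ \cite{HY}.

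We prove universality in every dimension in which Steinitz's theorem does not rule it out. A complex is \emph{$k$-neighborly} if any $k$ of its vertices form a face, and a $d$-polytope is \emph{neighborly} if it is $\lfloor d/2\rfloor$-neighborly.

\begin{thm}\label{thm:main}
Let $d\ge4$. Every open primary basic semialgebraic set $S$ defined over $\Z$ is stably equivalent to the realization space of a $\lfloor\frac{d-1}{2}\rfloor$-neighborly simplicial $(d-1)$-sphere. In particular, if $S$ is nonempty, it is stably equivalent to the realization space of
\begin{enumerate}
\item[\bf(i)] a \textbf{simplicial $4$-polytope}, and of
\item[\bf(ii)] a \textbf{neighborly simplicial $d$-polytope}, for each odd $d\ge5$.
\end{enumerate}
\end{thm}

The construction is effective, and this settles the complexity question.

\begin{cor}\label{cor:hard}
For each fixed $d\ge4$, it is $\exists\R$-complete, and hence NP-hard, to decide whether a simplicial $(d-1)$-sphere, given by its facets, is the boundary of a polytope. For odd $d$ this remains true for neighborly spheres.
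\end{cor}

Adiprasito and Padrol \cite{AP} conjectured more, namely universality of \emph{neighborly} $4$-polytopes. We neither prove nor disprove this. In even dimensions our polytopes miss neighborliness by one degree, so Theorem~\ref{thm:main} gives the simplicial part of their conjecture, and its neighborly part one dimension higher.

The proof stores $S$ in a convex polygon, which becomes the link of an edge of a $4$-polytope. Such a polytope can be read as a film: the vertices of the polygon move vertically at constant speeds, and the facets record the flips of the lower convex hull. Two extra vertices suffice to force three chosen flips to happen in a given order, and this order imposes a concurrency inequality on the polygon.

Several ingredients are borrowed. Using a polygon as memory goes back to Richter-Gebert \cite{RG}. Lemma~\ref{lem:diagram} adapts the ruler constructions and the perturbation technique of \cite{Mnev}\cite{Shor}\cite{JMSW}; prescribed orders of slopes also appear in work of Hoffmann and Merckx \cite{HM}. Lemma~\ref{lem:delete} is a local relative of Shemer's rigidity theorem \cite{Shemer}. Gaining neighborliness by two lexicographic liftings is due to Padrol \cite{Padrol}, see also \cite{GP}, and our sweeps below are an instance of that construction.

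\section{Universality for convex polygons}

A \emph{realization} of a simplicial $(d-1)$-sphere $K$ is a family of vectors in $\R^{d+1}$, indexed by the vertices, that spans a pointed cone with boundary complex $K$. As in \cite{AP}, the \emph{realization space} $\RS(K)$ is the set of realizations modulo $\mathrm{GL}(\R^{d+1})$, coordinatized by fixing a basis. We use the language of polytopes for these cones.

\emph{Stable equivalence}, written $\approx$, is generated by rational homeomorphisms with rational inverse and by stable projections \cite{AP}\cite{RG}. We need only one kind of stable projection. Say that $T\subset S\times\R^k$ arises from $S$ by a \emph{linear step} if it is defined by finitely many strict inequalities that are affine in the new coordinates, with coefficients that are rational functions defined on all of $S$, and if no fiber is empty. Such a projection has convex fibers and, by a partition of unity, a continuous section. So all our equivalences are also homotopy equivalences.

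A \emph{diagram} $\cD$ is a system of conditions on finitely many unknown points $(\xi,\eta)$ and lines $\eta=\sigma\xi+\beta$. It prescribes the order of all abscissas and the order of all slopes, ties allowed, and it prescribes for some point--line pairs that the point is above, on or below the line. It is \emph{strict} if it contains no ties and no incidences.

\begin{lem}\label{lem:diagram}
Every open primary basic semialgebraic set $S$ defined over $\Z$ is stably equivalent to the solution set of a strict diagram.
\end{lem}

\begin{proof}
Adjoin a variable $y$ with $y>0$ and $y+x_i>0$ for all $i$, take these positive quantities as coordinates, and apply $z\mapsto z/(1+z)$ to each. We may thus assume that $S=\{x\in(0,1)^k: f_1(x),\dots,f_r(x)>0\}$.

We first build a diagram with equalities, one object at a time. Each object is either \emph{free}, with no equality relating it to earlier objects, or \emph{determined}. A determined point lies on two earlier lines of different slopes, or lies on an earlier line and has the abscissa of an earlier point. Determined lines are defined dually.

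Start with two free points, the line through them, and a free line of larger slope. Using the maps $(\xi,\eta)\mapsto(a\xi+b,\,c\xi+d\eta+e)$ with $a,d>0$, normalize the points to $(0,0)$ and $(1,0)$ and the larger slope to $1$. Call $f$ a \emph{value} if $(0,f)$ has been constructed. Given a value $f$, an existing slope $\sigma$ and an existing abscissa $\xi$, we obtain the values $f\pm\sigma\xi$ by moving between the abscissas $0$ and $\xi$, once with slope $\sigma$ and once horizontally. This creates no new slope or abscissa. In particular we can add integers to values.

A value $f$ can be turned into a slope, by joining $(0,0)$ to $(1,f)$, or into an abscissa, by intersecting $\eta=f$ with $\eta=\xi$. Create the abscissas $2i$ and $2i+1$, and introduce $x_i$ as a free point with abscissa $2i+x_i$ between them. Then $x_i$ is a value. If the polynomials $f,g$ are values, create the abscissa $f+a$ and the slope $g+b$, where the integers $a,b$ are so large that these exceed all earlier abscissas and slopes throughout $(0,1)^k$. We then obtain the values $f\pm g$ and
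\[fg=(f+a)(g+b)-a(g+b)-b(f+a)+ab.\]
So we can construct all $f_j$, with orders of abscissas and slopes that are constant on $(0,1)^k$. Prescribe these orders, and require each $(0,f_j)$ to lie above the line $\eta=0$. The solution set is rationally equivalent to the product of $S$ with an open polyhedron.

Now remove the equalities. Consider the last determined object; by duality let it be a point $q$. It is the crossing of two lines, one of which may be the vertical through an earlier point. Replace $q$ by four free points, one in each open quadrant of these two lines, each inheriting all strict conditions on $q$. Order their abscissas in a way that is attainable arbitrarily close to $q$: as left, top, bottom, right if neither line is vertical, and otherwise with two points on either side of the tie. In any solution of the new diagram, the crossing lies in the convex hull of the four points, so it satisfies the conditions on $q$. Conversely, adding the four points to a solution of the old diagram is a linear step. Repeat until all objects are free.
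\end{proof}

We now pass to convex polygons, that is, realizations of a cycle in $\R^3$. The vertices of our polygons form four consecutive groups: the \emph{top arc}, a chain with edges $A_1,\dots,A_{4n}$, the \emph{bottom arc}, and a chain with edges $C_n,\dots,C_1$. Let $A=ee'$ and $C=cc'$ be edges of the two chains, with $e$ and $c$ nearer to the bottom arc. Their lines meet in a vector
\begin{equation}\label{eq:q}
q(A,C)=\alpha e-\alpha'e'=\gamma c-\gamma'c',\qquad \alpha,\alpha',\gamma,\gamma'>0.
\end{equation}
It lies beyond the edges between $A$ and $C$ on the bottom side, and beneath those on the top side.

A \emph{test} consists of a vertex $x$ of the top arc, a vertex $z$ of the bottom arc, two edges $A^+=A_{2k-1}$ and $A^-=A_{2k}$, and an edge $C=C_i$. The polygon \emph{passes} the test if $q(A^+,C)$ lies strictly on the same side of the line $xz$ as the $A$-chain, and $q(A^-,C)$ lies strictly on the other side.

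\begin{lem}\label{lem:polygon}
For every $S$ as above there is a labeled polygon with a family of tests, no two sharing a vertex $x$ or $z$, such that the set $\cY$ of realizations that pass all tests, modulo $\mathrm{GL}(\R^3)$, is stably equivalent to~$S$.
\end{lem}

\begin{proof}
Take a strict diagram $\cD$ from Lemma~\ref{lem:diagram}, with points $q_1,\dots,q_n$ of abscissas $\xi_1<\dots<\xi_n$ and lines $\ell_1,\dots,\ell_m$ of slopes $\sigma_1<\dots<\sigma_m$. Let $r_j$ be the number of points whose side of $\ell_j$ is prescribed. The top arc has vertices $x_{j,k}$ and the bottom arc has vertices $z_{j,k}$, where $|k|\le r_j$. Both arcs are ordered lexicographically from the $C$-chain to the $A$-chain. If the $k$th condition on $\ell_j$ puts $q_i$ below it, we test both chords $x_{j,k}z_{j,-k}$ and $x_{j,-k}z_{j,k}$ with the edges $A_{4i-3},A_{4i-2},C_i$. If it puts $q_i$ above, we use $A_{4i-1},A_{4i},C_i$ instead.

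Seen from $q(A,C)$, the vertices of each arc appear in their boundary order, and the side of $xz$ on which $q(A,C)$ lies tells which of $x,z$ appears first. Hence:
\begin{equation}\label{eq:nest}
\text{if both chords pass, then so does every chord $x_{j,k'}z_{j,k''}$ with $|k'|,|k''|\le k$.}
\end{equation}

The two chains span a polygon with one more edge $W$ at the top and one more edge $X$ at the bottom. Choose coordinates in which $W$ is at infinity, $X$ is a vertical line $\xi=R$, this polygon is to the right of $X$, and the $A$-chain is above the $C$-chain. Such coordinates are unique up to a triangular matrix with positive diagonal, so choosing them does not change the stable type. The \emph{marks} $p_h=q(A_h,C_{\lceil h/4\rceil})$ are finite points to the left of $X$. By a linear step, add a point $q_i$ in each open segment $p_{4i-2}p_{4i-1}$. We claim that the resulting set arises from the solutions of $\cD$ by the following linear steps, together with positive scalings of the vertices.

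\smallskip
(1) Choose numbers $\xi_1^-<\xi_1<\xi_1^+<\xi_2^-<\dots<\xi_n^+<R$ such that $\ell_1,\dots,\ell_m$ meet $X$ from bottom to top.

(2) For $i=n,\dots,1$ choose the slope $\kappa_i<\sigma_1$ of the line $C_i$ through $q_i$, subject to three requirements.
\begin{itemize}
\item[(a)] The segments $q_kq_{k+1}$ with $k<i$ have slope greater than $\kappa_i$.
\item[(b)] If $k\le i$ and $\cD$ prescribes the side of $\ell_j$ for $q_k$, then the line of slope $\kappa_i$ through $q_k$ is above $\ell_j$ at $\xi_k^-$ and below $\ell_j$ at $\xi_k^+$.
\item[(c)] The point $X\cap\ell_1$ is above $C_n$. For $i<n$, we have $\kappa_i>\kappa_{i+1}$, and the vertex $C_{i+1}\cap C_{i+2}$ is above $C_i$, where $C_{n+1}=X$.
\end{itemize}
A very negative $\kappa_n$ works. For $i<n$, any $\kappa_i$ slightly greater than $\kappa_{i+1}$ works, by (a) and (b) for $i+1$.

(3) Let $p_{4i-3}$ and $p_{4i}$ be the points of $C_i$ with abscissas $\xi_i^-$ and $\xi_i^+$. Choose $p_{4i-2}$ and $p_{4i-1}$ between them, to the left and to the right of $q_i$, so that they satisfy the same above/below conditions as $q_i$.

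(4) For $h=4n,\dots,1$ choose the inverse slope $\lambda_h>0$ of the line $A_h$ through $p_h$, with $\lambda_h\sigma_m<1$, subject to two requirements.
\begin{itemize}
\item[(a)] For $k<h$, the mark $p_{k+1}$ is to the right of the parallel to $A_h$ through $p_k$.
\item[(c)] The point $X\cap\ell_m$ is to the right of $A_{4n}$. For $h<4n$, we have $\lambda_h>\lambda_{h+1}$, and the vertex $A_{h+1}\cap A_{h+2}$ is to the right of $A_h$, where $A_{4n+1}=X$.
\end{itemize}
A small $\lambda_{4n}$ works, and then any $\lambda_h$ slightly greater than $\lambda_{h+1}$. We now have the two chains in convex position, and the lines $\ell_j$ cross both $W$ and $X$ in order.

(5) For $j=1,\dots,m$ choose $x_{j,0}$ on $\ell_j$, in convex position, so that $\ell_{j+1},\dots,\ell_m$ cross the new edge from $x_{j,0}$ to the $A$-chain in order. This asks for $x_{j,0}$ to be on a given side of these lines, and for their intersection points to be on a given side of the new edge, so it is linear in $x_{j,0}$. A point just beyond the previous such edge works. Choose the $z_{j,0}$ in the same way. By (2b) and (3), the chord $x_{j,0}z_{j,0}$ passes all tests that belong to $\ell_j$.

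(6) Add the other $x_{j,k}$ and $z_{j,k}$ one at a time, by increasing $|k|$ and in convex position. Require the conclusion of \eqref{eq:nest} for all tests and all chords present so far. A point close to the neighboring vertex of smaller $|k|$ works.

\smallskip
Every polygon built in this way passes the tests. Conversely, take a polygon that passes them, together with the points $q_i$, and let $\ell_j$ be the line $x_{j,0}z_{j,0}$. These chords are disjoint and separate the two chains. Together with convexity, this gives the order of the $\sigma_j$, their order along $X$, the bounds on $\kappa_i$ and $\lambda_h$, and (2c), (4c) and (5).

For $h<h'$, the mark $p_{h'}$ is strictly to the right of $A_h$, and it is on or above the line $C_i$ through $p_h$. Since $\lambda_h\kappa_i<1$, the abscissas of the marks increase. It also follows that the inequalities in (2a) and (4a) with index $k$ hold for $\kappa_k$ and $\lambda_k$, respectively. They persist for smaller slopes and for smaller positive inverse slopes, which proves (2a) and (4a).

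Finally, \eqref{eq:nest} gives (6), and shows that $\ell_j$ crosses $C_k$ between the two marks of each test. This yields the conditions of $\cD$, as well as (3) and the case $i=k$ of (2b). That condition also persists for smaller slopes.
\end{proof}

Inserting a further vertex into one of the arcs is a linear step. We use this to add two vertices to each arc, next to the $C$-chain, and one vertex $w$ to the bottom arc for each test. From now on $\cY$ refers to this enlarged polygon.

\section{Universality for simplicial $4$-polytopes}

To \emph{cover} a ball $B$ in a sphere $K$ by a new vertex $y$ means to replace $B$ by $y*\partial B$. A $3$-ball is \emph{stacked} if it is built from a tetrahedron by repeatedly gluing a tetrahedron with a new vertex onto a boundary triangle. It has no interior edges, so covering it destroys no edge. We call a stacked ball $B\subset K$ \emph{braced} if $pp'$ is an edge of $K$ whenever two facets $R\cup p$ and $R\cup p'$ of $B$ share a triangle $R$.

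\begin{lem}\label{lem:delete}
Let $K'$ arise from a $3$-sphere $K$ by covering a braced ball $B$ by $y$. A configuration realizes $K'$ if and only if its deletion of $y$ realizes $K$, and $y$ is beyond the facets in $B$ and beneath all other facets.
\end{lem}

\begin{proof}
Sufficiency is the beneath--beyond theorem \cite[Theorem~5.2.1]{Gr}. For necessity, write the vectors as $p=(p^\circ,\eta_p)$ with $y=(0,-1)$. The vertex figure at $y$ realizes $\partial B$. Cutting off its vertices of degree three one by one shows that $B$ triangulates it, and that $p^\circ p'^\circ$ crosses the interior of $R^\circ$ for any adjacent facets $R\cup p$ and $R\cup p'$ of $B$. So there is a relation
\[\lambda p+\lambda'p'=\textstyle\sum_{r\in R}\mu_r r+\nu y\qquad\text{with }\lambda,\lambda',\mu_r>0.\]
Applying a functional that supports the edge $pp'$ gives $\nu<0$. Hence the piecewise linear function on $B$ that interpolates the $\eta_p$ is strictly convex across each interior triangle, and so it is convex. A vertex $p\neq y$ outside $B$ lies strictly above its graph, since otherwise $p$ would be a nonnegative combination of other vertices. Thus the facets of $B$ are facets of the deletion, with $y$ beyond them. The other facets of $K$ are facets of $K'$. The boundary of the deletion therefore contains the sphere $K$, and so equals it.
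\end{proof}

We now define the sphere. Start with the boundary of the simplex on two new vertices $u,v$ and three vertices of the $C$-chain or the arcs that are not a vertex $w$, $x$ or $z$ of a test. At every stage, the link of $uv$ is the polygon formed by the other vertices introduced so far. The facets that contain $v$ but not $u$ form $v*T$ for a triangulation $T$ of this polygon. To \emph{sweep} a vertex $y$ that belongs between $e$ and $e'$ means to cover the stacked ball $v*T\cup\{uvee'\}$ by $y$. Afterwards $y$ is adjacent to all vertices, and $T$ is the fan from $y$.

First sweep all vertices other than the $w,x,z$ of the tests. End with the \emph{late} vertices, which are the vertices of the $A$-chain not of the form $A_{2k-1}\cap A_{2k}$.

Then treat the tests one after another. For each, sweep $w$, $x$ and $z$, obtaining spheres $K_w,K_x,K_z$. Let $a_1,\dots,a_m$ and $c_1,\dots,c_r$ be the vertices between $z$ and $x$ on the two sides of the current polygon, numbered from $z$, so that
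\[A^-=a_{i-1}a_i,\qquad A^+=a_ia_{i+1},\qquad C=c_jc_{j+1}.\]
The extra vertices ensure that $3\le j\le r-3$. In $K_z$, the link of $xz$ is the cycle $a_1\cdots a_m\,v\,c_r\cdots c_1$. Cover the two stacked balls
\begin{align*}
B_{x'}&=xz*(a_i\cdots a_m\,v\,c_r\cdots c_{j+1})\ \cup\ \{uvxc_r\},\\
B_{z'}&=xz*(a_i\cdots a_1\,c_1\cdots c_j)\ \cup\ \{uza_1c_1,\ uvzc_1\}
\end{align*}
by new vertices $x'$ and $z'$, obtaining $K_{x'}$ and then $K_{z'}$. Here the parentheses denote paths. These \emph{twins} enter the polygon between $x$ and $c_r$, and between $z$ and $c_1$. Let $K$ be the sphere obtained after the last test.

All covered balls are braced. Indeed, $u$ and $v$ are adjacent to all vertices. Each new vertex is adjacent to all vertices within distance three on the current polygon, so any two vertices within that distance are adjacent. Just before a sweep, $T$ is either a fan or, directly after a test, the fan from $z$ on the polygon without $x$ and $z'$, together with the triangles $a_mxx'$ and $zz'c_1$. So each pair $pp'$ that has to be checked, for a sweep or a twin, contains $u$ or $v$, or has distance at most three, or is the edge $xz$ of the preceding test. By Lemma~\ref{lem:delete}, \emph{every realization of $K$ restricts to realizations of all the intermediate spheres.}

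To describe realizations, identify $\R^5$ with the product of $\R^3$ and the space of affine functions of a \emph{time} $t\in[0,1]$. Normalize $u=(0,t)$ and $v=(0,1-t)$. Write the other vertices as $p=(\bar p,h_p)$, with \emph{position} $\bar p$ and \emph{height} $h_p$; the three initial ones have fixed positions and height zero. The positions form a convex polygon.

A face that does not contain both $u$ and $v$ is supported by a functional
\[p\longmapsto h_p(t)-L(\bar p),\]
with $t\in[0,1]$ and $L$ linear. Its polygon vertices then form a \emph{lower} face at time $t$. The lower faces at a given time subdivide the polygon, and the times at which a given set is lower form an interval. Each facet not containing both $u$ and $v$ has a unique time. This time is $0$ if the facet contains $u$, and $1$ if it contains $v$. The remaining facets are \emph{flips}: quadrilaterals in which one lower diagonal gives way to the other.

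Suppose that $y$ is swept when $T$ is the fan from $y_0$. The new flips are the $y*\tau$ with $\tau\in T$. Each creates a diagonal through $y$, which stays lower until time $1$. Consecutive flips $yy_0ee'$ and $yy_0e'e''$ create and destroy the triangle $yy_0e'$. Therefore:
\begin{equation}\label{eq:order}
\text{the diagonals $ye$ appear in order along both boundary paths from $y$ to $y_0$.}
\end{equation}

Fix a test and a time $s$. For $E\in\{A^-,A^+,C\}$, let $L_E$ be the linear function that interpolates the heights at time $s$ of $x$ and the endpoints of $E$. Let $A=ee'$ be $A^-$ or $A^+$, with notation as in \eqref{eq:q}, and put $\Delta=L_A-L_C$. Write $q=q(A,C)=\mu\bar z+\nu\bar x+\omega\bar e$. The line $xe$ separates $z$ from $e'$, so $\mu>0$. The test asks for $\omega<0$ if $A=A^-$, and for $\omega>0$ if $A=A^+$. Since $\Delta(\bar x)=0$, we have
\begin{equation}\label{eq:key}
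\mu\,\Delta(\bar z)=\Delta(q)-\omega\,\Delta(\bar e),
\end{equation}
where
\[\Delta(q)=\big(\alpha h_e(s)+\gamma'h_{c'}(s)\big)-\big(\alpha'h_{e'}(s)+\gamma h_c(s)\big),\qquad \Delta(\bar e)=h_e(s)-L_C(\bar e).\]
So $\Delta(q)$ does not depend on $h_x$, and it is negative exactly when the diagonal $ec'$ passes below $e'c$ at time~$s$.

\begin{lem}\label{lem:forced}
Take a realization of $K$ and a test, and let $s$ be the time of the flip $xzc_jc_{j+1}$. Then
\begin{enumerate}
\item[(T1)] all flips of $K_x$ occur before $s$, and
\item[(T2)] $L_{A^+}(\bar z)<L_C(\bar z)<L_{A^-}(\bar z)$.
\end{enumerate}
Moreover, the positions pass the test.
\end{lem}

\begin{proof}
In $K_{z'}$, the link of $xz$ is the cycle $a_i\,z'\,c_j\,c_{j+1}\,x'$. Only $a_i$ lies on the $A$-side of $xz$. At time $s$ the diagonal $xz$ is lower, so the lower cell on its $A$-side is the triangle $xza_i$. This triangle is then also lower in $K_z$, where it is created by the flip $xza_{i-1}a_i$ and destroyed by $xza_ia_{i+1}$. So at time $s$, the vertex $z$ is below the plane of $x$ and $A^-$, and above that of $x$ and $A^+$. Since $h_z(s)=L_C(\bar z)$, this is (T2).

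By \eqref{eq:order} for the sweep of $z$, each of the edges $xa_k$ with $k\le i$ and $xc_k$ with $k\le j+1$ is lower in $K_z$ at some time no later than $s$. The same then holds in $K_x$. The vertex $w$ is one of these $a_k$ or $c_k$, because it lies on the bottom arc. So \eqref{eq:order} for the sweep of $x$ shows that in $K_x$ all diagonals through $x$ have appeared by time $s$. The lower subdivision of $K_x$ is therefore the fan from $x$ throughout $[s,1]$, which is (T1). In particular, $\Delta(\bar e)>0$ in \eqref{eq:key}.

Among $e,e',c,c'$, the vertex swept last is the late one, which is $e=a_{i-1}$ for $A^-$ and $e'=a_{i+1}$ for $A^+$. Consider the diagonal of this quadrilateral through the late vertex. It belongs to the fan left by that sweep, so it passes below the other diagonal at time $1$. It is also an edge of $K_x$ that is not in the fan from $x$, so by (T1) it is lower at some time before $s$. Heights are affine in time, so it passes below the other diagonal at time $s$ too.

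For $A^-$ we now have $\Delta(q)<0<\Delta(\bar z)$, and \eqref{eq:key} gives $\omega<0$. For $A^+$ we have $\Delta(\bar z)<0<\Delta(q)$, and so $\omega>0$.
\end{proof}

\begin{lem}\label{lem:four}
We have $\RS(K)\approx\cY$.
\end{lem}

\begin{proof}
Start from $\cY$, and choose the heights and the twins in the order of the construction. At each step we impose the beneath--beyond conditions of Lemma~\ref{lem:delete}, which are linear in the new vertex. For facets containing $uv$ they follow from convex position. We have to check that the fibers are nonempty.

For a sweep of a vertex $y$ other than the $x$ or $z$ of a test, take $h_y=\theta(s_0-t)$, where $s_0<1$ is later than all flips so far and $\theta$ is large. A test is handled in five linear steps, after $w$ has been swept.

(1) Choose $s\in(0,1)$ later than all flips of $K_w$.

(2) Choose $h_x$ so that, in addition to the sweep conditions, (T1) and (T2) hold. Condition (T1) says that at time $s$ the vertex $x$ is below the plane of every triangle of the fan from $w$. So both conditions are linear in $h_x$. Take $h_x=\theta(s_0-t)$, with $s_0<s$ later than all flips of $K_w$. As $\theta\to\infty$ we have $\Delta(\bar e)\to+\infty$, while $\Delta(q)$ is fixed. By \eqref{eq:key}, $\Delta(\bar z)$ eventually has the sign of $-\omega$. This is (T2), because the positions pass the test.

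(3) Put $h_z=L_C(\bar z)+\theta(s-t)$, and choose $\theta$ so that $z$ is a sweep. By (T1), any large $\theta$ works. Now $s$ is the time of the flip $xzc_jc_{j+1}$, so $s$ and $\theta$ are rational functions of the realization. By (T2), the flips $xza_{i-1}a_i$ and $xza_ia_{i+1}$ occur before and after $s$, respectively.

(4) Choose $x'$, requiring also that its position fits convexly into the polygon formed by all vertices of $\cY$ and the earlier twins. By (T1) and \eqref{eq:order}, the ball $B_{x'}$ consists of $uvxc_r$ and the facets through $x$ whose time is greater than $s$. Let $\bar y$ be any admissible position, let $s'$ be slightly greater than $s$, and put
\[x'=x+\ep\,(\delta\bar y,\ s'-t).\]
Its position is admissible for all $\ep,\delta>0$. The functional of a facet through $x$ with time $t_0$ takes the value $\ep(s'-t_0-\delta L(\bar y))$ on $x'$, which has the required sign for small $\delta$. For small $\ep$, the point $x'$ is beneath all facets that miss $x$.

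(5) Choose $z'$, again with an admissible position. The edge $x'z$ is lower at time $1$, and it crosses $xc_{j+1}$, which is lower at time $s$. So all facets through $x'z$ are later than $s$. Hence $B_{z'}$ consists of $uvzc_1$ and the facets through $z$ whose time is less than $s$. As before,
\[z'=z+\ep\,(\delta\bar y,\ t-s')\]
works, where now $s'$ is slightly less than $s$ and $\bar y$ is an admissible position for $z'$.

Every configuration obtained in this way realizes $K$. By Lemmas~\ref{lem:delete} and~\ref{lem:forced}, every realization of $K$ is obtained.
\end{proof}

Lemmas~\ref{lem:polygon} and~\ref{lem:four} prove Theorem~\ref{thm:main} for $d=4$.

\section{Universality for neighborly polytopes in fixed dimension}

A \emph{sequence} $\cK=(K_{d+1},\dots,K_n)$ consists of PL $(d-1)$-spheres $K_k$ on the vertices $p_1,\dots,p_k$, such that every facet of $K_k$ that misses $p_k$ is a facet of $K_{k-1}$. The other facets of $K_{k-1}$ form a ball $B_k$, which $p_k$ covers. Let $\RS(\cK)\subset\RS(K_n)$ consist of the realizations that restrict to realizations of all $K_k$.

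We call $\cK$ \emph{rigid} if $\RS(\cK)=\RS(K_n)$. We call it \emph{half rigid} if, in any realization of $K_n$ that restricts to a realization of $K_{k-1}$, the vertex $p_k$ is beneath the facets of $K_{k-1}$ outside $B_k$.

The two \emph{lexicographic liftings} $\cK^+$ and $\cK^-$ have the vertices $o,p_1,\dots,p_n$ and start with the boundary of a $(d+1)$-simplex. In $\cK^+$, the vertex $p_k$ covers $o*B_k$. In $\cK^-$, it covers $o*B_k$ together with all facets that miss $o$. In both cases the link of $o$ in $K_k^\pm$ is $K_k$.

\begin{lem}\label{lem:lift}
Let $\cK$ be a sequence.
\begin{enumerate}
\item[\bf(i)] We have $\RS(\cK^\pm)\approx\RS(\cK)$.
\item[\bf(ii)] If $\cK$ is rigid, then $\cK^-$ is half rigid. If $\cK$ is half rigid, then $\cK^+$ is rigid.
\item[\bf(iii)] The sphere $K_n^+$ contains $o*K_n$ and every $K_k$. If $K_n$ is $m$-neighborly, then the last sphere of $(\cK^-)^+$ is $(m+1)$-neighborly.
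\end{enumerate}
\end{lem}

\begin{proof}
(i) Contract $o$. Over a realization of $\cK$, the $o$-coordinates of $p_{d+2},\dots,p_n$ range successively over open half-lines, given by the condition of being beneath, or beyond, all facets that miss $o$. These are linear steps.

(ii) In $\cK^-$, the facets that $p_k$ does not cover contain $o$, so the first claim follows by contracting $o$. For the second, take a realization of $K_n^+$, and assume inductively that it restricts to one of $K_{k-1}^+$. Facets that miss $o$ are never covered, so $p_k$ is beneath them. By half rigidity, $p_k$ is beneath $o*F$ for $F\notin B_k$. For $F\in B_k$, the ridge $F$ lies in two facets of $K_n^+$ that miss $o$, namely $F\cup p_k$ and a facet of $K^+_{k-1}$. Their projections along $o$ have disjoint interiors, so they lie on opposite sides of $F$. Hence $p_k$ is beyond $o*F$, and we have a realization of $K_k^+$.

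(iii) Each facet of $K_k$ lies in a facet of $K_k^+$ that misses $o$, and that facet is never covered. This gives the first claim. Apply it to $\cK^-$, and let $F$ be a set of $m+1$ vertices. If $F$ contains one of the two new vertices, it lies in the join of $K_n$ with these two, and is a face. Otherwise let $p_k$ be the last vertex of $F$; we may assume $k>d+1$. Then $F\setminus p_k$ is a face of $K_n$, hence of $K_k$, and so it lies in a facet of $K_k$ that misses $p_k$. Thus $F$ is a face of $K_k^-$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
We find, for each $d\geq4$, a rigid sequence of $(d-1)$-spheres whose last sphere is $\lfloor\frac{d-1}2\rfloor$-neighborly and whose realization space is stably equivalent to $S$. By Lemma~\ref{lem:lift}, the operation $\cK\mapsto(\cK^-)^+$ leads from $d$ to $d+2$. For $d=4$ we take the sequence of the previous section. It remains to treat $d=5$.

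In each test, introduce the vertices in the order $x,x',z',z$. The corresponding spheres are $K_x$, $K'$, $K''$ and $K_{z'}$. Here $K'$ arises from $K_x$ by sweeping $x'$, and $K''$ is $K_{x'}$ with $z$ renamed $z'$. From the description of $B_{x'}$ and $B_{z'}$, the facets of $K_{x'}$ that miss $z$ belong to $K'$, and the facets of $K_{z'}$ that miss $z$ belong to $K''$. So we obtain a sequence $\cK$ that ends in $K$.

This sequence is half rigid. Indeed, a realization of $K$ realizes all spheres of the original sequence, so only the three new steps need attention. The facets of $K_x$ that $x'$ does not cover either belong to $K_{x'}$ or contain $uv$, and in the second case $x'$ is beneath them by convex position. The facets left uncovered by $z'$ and by $z$ belong to $K_{z'}$.

Inside $\RS(K)$, the space $\RS(\cK)$ is defined by two further conditions for each test. The first is that $x'$ is a sweep over $K_x$. The second is that $z'$ is beneath and beyond the same facets of $K'$ as $z$. These conditions are linear in $x'$ and in $z'$, so we may add them to steps (4) and (5) in the proof of Lemma~\ref{lem:four}. The point $x'$ chosen there satisfies the first: by (T1), the facets of $K_x$ through $x$ with time greater than $s$ are exactly those in $v*T$. The point $z'$ chosen there satisfies the second, because it is close to $z$. Hence $\RS(\cK)\approx\cY\approx S$.

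In $\cK$, every vertex is adjacent to all earlier ones when it is introduced. For sweeps this is clear, and for $z'$ and $z$ it holds because $z$ is adjacent to all vertices in both $K_{x'}$ and $K_{z'}$. By Lemma~\ref{lem:lift}, the sequence $\cK^+$ is rigid, its last sphere is $2$-neighborly, and $\RS(\cK^+)\approx S$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:hard}}]
Polytopality is expressed by determinant inequalities of fixed degree, so it lies in $\exists\R$. For hardness, we use that realizability of uniform acyclic oriented matroids of rank $3$ is $\exists\R$-complete \cite{Mnev}\cite{Shor}. An instance is a system of strict quadratic inequalities with six terms each and coefficients $\pm1$. If it is solvable, then it is solvable in the open unit cube.

For such a system, the integers $a,b$ in Lemma~\ref{lem:diagram} are polynomially bounded. Removing the equalities replaces each object by at most four. The polygon has linear size in the number of objects and above/below conditions. For fixed $d$, the remaining constructions take polynomial time. The resulting sphere is polytopal if and only if the system is solvable.
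\end{proof}

\end{document}
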